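\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\osc}{osc}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}

\title[The Leibniz rule on fractals]{The Leibniz Rule and Pseudo-differential Operators with Variable Coefficients on Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a fractal the product of two smooth functions is usually not smooth. We determine exactly how much regularity survives. On every doubling space with two-sided heat kernel estimates of walk dimension $\beta\ge2$, the fractional Leibniz rule in $L^p$ holds at an order $s<\beta$ if and only if $s<\sigma(p)$, where $\sigma(p)/2$ is the H\"older exponent, measured in $L^{2p}$, of solutions of Poisson's equation. If $\beta>2$, then $\sigma(p)<\beta$ and the rule fails at every order $s\ge\sigma(p)$. On nested fractals and Sierpinski carpets the same number decides which Sobolev spaces are algebras. As an application we obtain a symbolic calculus for pseudo-differential operators with variable coefficients on the sharp range of Sobolev spaces, and we prove the conjecture of Ionescu, Rogers and Strichartz that those of order zero are Calder\'on-Zygmund operators.
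\end{abstract}

\maketitle

\section{Introduction}

This paper is about the multiplication of functions on spaces that carry a Laplacian with sub-Gaussian heat kernel estimates, and about its consequences for pseudo-differential operators. Nested fractals and Sierpinski carpets are the main examples. Manifolds and divergence form operators with Gaussian estimates are included as well.

Ionescu, Rogers and Strichartz \cite{IRS} developed a calculus of operators with constant coefficients on such spaces. For variable coefficients they proved $L^p$ boundedness at order zero and conjectured the Calder\'on-Zygmund property; $L^p$ bounds for wider classes were later given in \cite{BF14}. No symbolic calculus was obtained in \cite{IRS}. The obstacle is the theorem of Ben-Bassat, Strichartz and Teplyaev \cite{BST} that on the Sierpinski gasket the square of a non-constant function in the domain of $\Delta$ never lies in that domain. Any calculus with variable coefficients must therefore break down at some order, and the question is where.

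At bottom this is a question about the Leibniz rule. Write $A=-\Delta$ and regard $A$ as an operator of order $\beta$, the walk dimension. The rule at order $s$ reads
\begin{equation}\label{eq:leibniz}
\|A^{s/\beta}(fg)\|_p\lesssim\|f\|_\infty\|A^{s/\beta}g\|_p+\|g\|_\infty\|A^{s/\beta}f\|_p .
\end{equation}
On $\mathbb R^n$ it holds for all $s>0$ and $1<p<\infty$ \cite{Str67,KP}. Sufficient conditions on groups, manifolds and Dirichlet spaces were found in \cite{CRT,BBR,BCF,BF18}. In the other direction, Coulhon and Rogers \cite{CR} produced fractals on which it fails for a wide range of $s$ and $p$. As far as we know, the dividing line has not been identified on any fractal, not even for $p=2$ on the gasket, where these Sobolev spaces go back to \cite{Str03}.

After fixing the hypotheses in Section \ref{sec:background}, we find that line in Section \ref{sec:sobolev}. Let $\alpha(q)$ be the best H\"older exponent, in the $L^q$ sense, of functions with bounded Laplacian. Theorem \ref{thm:main} says that for $s<\beta$ the rule \eqref{eq:leibniz} holds if and only if
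\[
s<\sigma(p):=2\alpha(2p).
\]
In particular it always fails at a critical order $\sigma(p)<\beta$. On self-similar spaces the failure is as strong as it can be: there is a smooth function whose square is not in the Sobolev space of order $\sigma(p)$. On p.c.f.\ sets an exponent of the same kind as $\alpha$ was used by Cao and Qiu \cite{CQ} to compare scales of Besov spaces, and $\alpha(\infty)$ is essentially the weak Bakry-\'Emery exponent of \cite{ABCRST}.

Section \ref{sec:fractals} shows that $\sigma(p)<\beta$ for all $p>1$ whenever $\beta>2$, so that on fractals the criterion applies to every $s>0$. This gives a quantitative form of the theorem of \cite{BST} on all such spaces. We then compute the exponent in two cases. On the Sierpinski gasket, the bounded functions in the $L^2$ domain of $(-\Delta)^\theta$ form an algebra if and only if
\[
\theta<\frac{\log(625/33)}{\log25}=0.9137\ldots
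\]
On the Vicsek set $\sigma(p)=2+\log(5/3)/(p\log3)$. We do not have a closed formula on the carpet.

In Section \ref{sec:psdo} we return to the operators of \cite{IRS}. They act on the $L^p$ Sobolev spaces of orders $-\sigma(p')<s<\sigma(p)$, and on self-similar fractals this interval is optimal. Within it, compositions and adjoints are given by the usual formulas up to lower order terms, and elliptic operators are Fredholm and satisfy elliptic regularity. We also prove the Calder\'on-Zygmund conjecture, which turns out to be the easiest of these statements.

The Euclidean proofs use gradients and smooth cut-offs, and neither is available here. We start instead from the classical formula for the defect in the product rule for a fractional Laplacian, which is the square of Stein's square function \cite{Ste61}. We estimate it with Hedberg's device \cite{Hed}. To exclude the endpoint we first pass from a global inequality to a local one without any loss, and then use the idea behind the Datko-Pazy theorem \cite{Paz}. The inequality $\sigma(p)<\beta$ comes from applying, at every scale, the chaining argument by which Kajino and Murugan \cite{KM} proved that energy measures are singular.

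\section{Background}\label{sec:background}

Throughout, $(X,d)$ is a complete geodesic metric space with more than one point, $\mu$ is a doubling measure on it, and $V(x,r)=\mu(B(x,r))$. We are given a strongly local regular Dirichlet form $(\E,\F)$ on $L^2(\mu)$ with generator $\Delta=-A$. We assume that $P_t=e^{-tA}$ has a continuous kernel which, for some $\beta\ge2$ and all $t>0$, is bounded above and below by expressions of the form
\begin{equation}\label{eq:heat}
\frac{c_1}{V(x,t^{1/\beta})}\exp\Bigl(-c_2\Bigl(\frac{d(x,y)^\beta}{t}\Bigr)^{1/(\beta-1)}\Bigr).
\end{equation}
We denote this kernel by $h_t(x,y)$. Nested fractals with their geodesic metric \cite{FHK,Bar} and generalized Sierpinski carpets \cite{BB,BBKT} satisfy these hypotheses, with $\beta>2$ for the genuinely fractal ones. Manifolds with non-negative Ricci curvature and uniformly elliptic divergence form operators satisfy them with $\beta=2$.

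The notation $u\lesssim v$ means $u\le Cv$, with $C$ independent of the functions, points and scales involved, and $u\sim v$ means $u\lesssim v\lesssim u$. We write $\M$ for the Hardy-Littlewood maximal operator and $\|f\|_{q,B}$ for the $L^q$ norm with respect to $\mu|_B/\mu(B)$. Functions are real-valued until Section \ref{sec:psdo}. Suppose $B$ is a ball of radius $\rho$, $f\in\F_{\mathrm{loc}}(B)$ is continuous, and $Af$, taken in the weak sense, is bounded on $B$. Then we put
\[
[f]_B=\sup_B|f|+\rho^\beta\|Af\|_{L^\infty(B)} .
\]
Two measures of oscillation will be used:
\[
o_rf(x)=\osc_{B(x,r)}f,\qquad \omega_rf(x)=\|f-f(x)\|_{2,B(x,r)} .
\]

We need the following standard consequences of \eqref{eq:heat}; see \cite{Dav,BBK,AB,GHL,KM}. Here $B$ has radius $\rho$.

\begin{itemize}
\item[(H1)] We have $P_t1=1$, and $t^k|\partial_t^kh_t|$ has an upper bound of the form \eqref{eq:heat}. Hence $t^k|A^kP_tf(y)|\lesssim\M f(x)$ when $d(x,y)\lesssim t^{1/\beta}$.
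\item[(H2)] The diffusion started at $x$ leaves $B(x,r)$ before time $t$ with probability $\lesssim\exp(-c(r^\beta/t)^{1/(\beta-1)})$.
\item[(H3)] (Mean value and H\"older inequalities.) We have
\[
\sup_B|f|\lesssim\|f\|_{2,2B}+\rho^\beta\|Af\|_{L^\infty(2B)} .
\]
There is $\kappa_0>0$ such that $o_rf\lesssim(r/\rho)^{\kappa_0}[f]_{2B}$ on $B$ for $r\le\rho$.
\item[(H4)] (Poincar\'e and Caccioppoli inequalities.) If $\nu_f$ is the energy measure of $f$ and $f_B$ is its mean on $B$, then for a fixed $\Lambda\ge1$
\begin{gather*}
\int_B|f-f_B|^2\,d\mu\lesssim\rho^\beta\nu_f(\Lambda B),\\
\nu_f(B)\lesssim\int_{2B}\bigl(\rho^{-\beta}|f|^2+\rho^\beta|Af|^2\bigr)\,d\mu .
\end{gather*}
\end{itemize}

If $X$ is compact, a function is called \emph{smooth} if it lies in $\dom A^n$ for all $n$. In that case $\osc_Xf\lesssim\|Af\|_\infty$, so balls of radius larger than the diameter impose no new conditions in what follows.

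We call a compact $X$ \emph{locally self-similar} if there is $\rho_0>0$ with the following property. For every ball $B$ of radius $\rho$ there are a ball $B'$ of radius $\rho'\ge\rho_0$ and a bijection $2B\to2B'$ which multiplies distances by $\rho'/\rho$, multiplies $\mu$ by a constant, and carries $\rho^\beta A$ to $(\rho')^\beta A$. Nested fractals, compact fractafolds built from them, and generalized Sierpinski carpets are locally self-similar. Indeed, the cells near a given cell form one of finitely many patterns, and each pattern that occurs already occurs at a bounded level.

\section{Products in Sobolev spaces}\label{sec:sobolev}

For $1<p<\infty$ and $s\ge0$ the Sobolev space $L^p_s$ is $(I+A)^{-s/\beta}L^p$, the domain of $A^{s/\beta}$ in $L^p$. The following exponents govern everything in this paper.

\begin{defn}\label{def:alpha}
For $2\le q\le\infty$ let $\alpha(q)$ be the supremum of those $a\in[0,\beta/2]$ for which
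\begin{equation}\label{eq:alpha}
\|o_rf\|_{q,B}\lesssim(r/\rho)^a[f]_{2B}
\end{equation}
for all balls $B$ of radius $\rho$, all $r\le\rho$ and all $f$. Put $\sigma(p)=2\alpha(2p)$ and $\kappa=\alpha(\infty)$.
\end{defn}

By (H3) we have $\kappa>0$, and (H3) together with (H4) gives $\alpha(2)=\beta/2$.H\"older's inequality gives
\begin{equation}\label{eq:concave}
\alpha(q)\ \ge\ \alpha(q_1)\ \ge\ \frac q{q_1}\,\alpha(q)+\Bigl(1-\frac q{q_1}\Bigr)\kappa,\qquad q\le q_1 .
\end{equation}
In particular $\sigma(p)\ge\beta/p+2\kappa(1-1/p)$.

In the rest of this section $1<p<\infty$, $0<s<\beta$ and $\theta=s/\beta$. Recall from \cite{BBW} that $u\in L^p$ belongs to $L^p_s$ if and only if
\[
c_\theta\int_\varepsilon^\infty(u-P_tu)\,t^{-1-\theta}\,dt
\]
converges in $L^p$ as $\varepsilon\to0$. Here $c_\theta>0$ is a normalizing constant, and the limit is $A^\theta u$. Set
\[
\Gamma_s(f,g)(x)=c_\theta\int_0^\infty\!\!\int_X(f(x)-f(y))(g(x)-g(y))\,h_t(x,y)\,d\mu(y)\,\frac{dt}{t^{1+\theta}}
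\]
and $\Gamma_s(f)=\Gamma_s(f,f)$.

\begin{lem}\label{lem:defect}
Let $f,g\in L^p_s\cap L^\infty$. Then
\begin{equation}\label{eq:gamma}
\Gamma_s(f)\sim\sum_{k\in\mathbb Z}2^{-ks}(\omega_{2^k}f)^2 ,
\end{equation}
and $f^2\in L^p_s$ if and only if $\Gamma_s(f)\in L^p$. If $\Gamma_s(f),\Gamma_s(g)\in L^p$, then $fg\in L^p_s$ and
\begin{equation}\label{eq:defect}
A^\theta(fg)=fA^\theta g+gA^\theta f-\Gamma_s(f,g).
\end{equation}
\end{lem}

\begin{proof}
Let $r=t^{1/\beta}$. By \eqref{eq:heat} and doubling, the inner integral in $\Gamma_s(f)$ is $\gtrsim(\omega_rf)^2$ and $\lesssim\sum_{n\ge0}e^{-c2^n}(\omega_{2^nr}f)^2$. Integration in $t$ gives \eqref{eq:gamma}. Since $P_t1=1$,
\begin{multline*}
(I-P_t)(fg)(x)=f(x)(I-P_t)g(x)+g(x)(I-P_t)f(x)\\
-\int(f(x)-f(y))(g(x)-g(y))\,h_t(x,y)\,d\mu(y).
\end{multline*}
Integrate this against $c_\theta t^{-1-\theta}dt$ over $t>\varepsilon$. The last term is dominated by $\Gamma_s(f)^{1/2}\Gamma_s(g)^{1/2}$, and it is monotone in $\varepsilon$ when $f=g$. The remaining claims follow by dominated and monotone convergence.
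\end{proof}

\begin{lem}\label{lem:suff}
Suppose $s<\sigma(p)$ and $1/p=1/p_1+1/p_2$ with $p_1,p_2\in[p,\infty]$. Then for $f\in L^p_s\cap L^\infty$
\[
\|\Gamma_s(f)\|_p\lesssim\|f\|_{p_1}\|A^\theta f\|_{p_2}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:concave} we may fix a finite $q>2p$ and an $a>s/2$ for which \eqref{eq:alpha} holds. Let $g=A^\theta f$, $t_j=2^{j\beta}$, and
\[
f_j=(P_{t_j}-P_{t_{j+1}})f=\int_{t_j}^{t_{j+1}}AP_tf\,dt,\qquad G_j=\min(\M f,\,2^{js}\M g).
\]
For $n=1,2$ we have $A^nP_tf=c\int_0^\infty\tau^{\theta-1}A^nP_{t+\tau}g\,d\tau$. Applying (H1) to this formula, and also directly to $f$, we obtain
\begin{equation}\label{eq:fj}
[f_j]_{B(x,3\cdot2^j)}\lesssim G_j(x)\qquad\text{for all }x.
\end{equation}
Splitting the sum at the index where the two terms in the minimum are comparable gives
\begin{equation}\label{eq:hedberg}
\sum_j2^{-js}G_j^2\lesssim\M f\cdot\M g .
\end{equation}

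As $t\to0$, $P_tf\to f$ boundedly almost everywhere. As $t\to\infty$, $o_rP_tf\to0$ by (H1) and (H3). Thus $\omega_rf\le\sum_j\omega_rf_j$ almost everywhere, and for any $\varepsilon>0$
\begin{equation}\label{eq:cs}
(\omega_{2^k}f)^2\lesssim\sum_j2^{\varepsilon|j-k|}(\omega_{2^k}f_j)^2 .
\end{equation}

Take $w\ge0$ with $\|w\|_{p'}=1$. Let $e=(q/2)'$ and $w^*=(\M w^e)^{1/e}$. Since $e<p'$, we have $\|w^*\|_{p'}\lesssim1$.

Let $k\le j$ and let $B$ be a ball of radius $2^j$. By H\"older's inequality, \eqref{eq:alpha} and \eqref{eq:fj},
\[
\int_B(\omega_{2^k}f_j)^2w\,d\mu\le\mu(B)\,\|o_{2^k}f_j\|_{q,B}^2\,\|w\|_{e,B}\lesssim2^{-2a(j-k)}\int_BG_j^2w^*\,d\mu .
\]
Summing over a cover with bounded overlap gives the same inequality with $X$ in place of $B$.

If $k>j$, then $(\omega_{2^k}f_j)^2(x)\lesssim G_j(x)^2+\|G_j\|^2_{2,B(x,2^k)}$. Fubini's theorem then gives $\int(\omega_{2^k}f_j)^2w\,d\mu\lesssim\int G_j^2w^*\,d\mu$.

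Insert these two estimates in \eqref{eq:gamma} and \eqref{eq:cs}, with $\varepsilon<\min(s,2a-s)$, and sum over $k$. The result is
\[
\int\Gamma_s(f)\,w\,d\mu\lesssim\int\sum_j2^{-js}G_j^2\,w^*\,d\mu .
\]
The lemma follows from \eqref{eq:hedberg} and the maximal theorem.
\end{proof}

The converse is contained in the next lemma. Note that its conclusion is a strict inequality.

\begin{lem}\label{lem:nec}
Suppose that for each $\delta\in(0,1)$ there is a constant $C_\delta$ such that
\begin{equation}\label{eq:hyp}
\|\Gamma_s(P_{(\delta\rho)^\beta}F)\|_{p,B}\le C_\delta\,\rho^{-s}
\end{equation}
whenever $B$ is a ball of radius $\rho$ and $|F|\le1_{2B}$. Then $s<\sigma(p)$. If $X$ is locally self-similar, it suffices to assume \eqref{eq:hyp} for $\rho\ge\rho_0$.
\end{lem}

\begin{proof}
Put $q=2p$ and $a=s/2$. Call a pair $(B,f)$ \emph{admissible} if $[f]_{2B}\le1$. With $\rho$ the radius of $B$, define
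\[
b_n(B,f)=2^{na}\|o_{2^{-n}\rho}f\|_{q,B},\qquad U_n=\sup\Bigl(\sum_{m=0}^nb_m(B,f)^q\Bigr)^{1/q},
\]
where the supremum is over admissible pairs. Each $U_n$ is finite because $b_m\le2^{ma+1}$. If $X$ is locally self-similar, the supremum is unchanged when restricted to $\rho\ge\rho_0$.

\emph{Step 1: the numbers $U_n$ are bounded.}
Let $(B,f)$ be admissible and put $F=f1_{2B}$. For $x\in\frac74B$ apply Dynkin's formula to $f$, stopping at the exit time from $B(x,\rho/8)$. Together with (H2) this gives
\begin{equation}\label{eq:dynkin}
|P_tF-F|\lesssim t/\rho^\beta\qquad\text{on }\tfrac74B,\text{ for all }t>0.
\end{equation}
Let $\delta\le1/4$ be a power of $2$. For $i\ge0$ put $\rho_i=2^{-i}\delta\rho$ and $t_i=\rho_i^\beta$. On $\frac32B$ we then have $f=u+\sum_{i\ge0}W_i$, where
\[
u=P_{t_0}F,\qquad W_i=P_{t_{i+1}}\bigl(F-P_{t_i-t_{i+1}}F\bigr).
\]
The function in parentheses is bounded by $2$ on $X$, and by a multiple of $(\rho_i/\rho)^\beta$ on $\frac74B$. Hence (H1) gives
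\begin{equation}\label{eq:Wi}
|W_i|+\rho_i^\beta|AW_i|\lesssim(\rho_i/\rho)^\beta\qquad\text{on }\tfrac32B,
\end{equation}
with a constant independent of $\delta$.

Consider the radii $r=2^{-m}\rho$ with $2\le m\le n$. For those with $r\le\rho_i$, cover $B$ with bounded overlap by balls of radius $\rho_i$ centered in $B$, and apply the definition of $U_n$ to $W_i$ on each of them. For those with $r>\rho_i$, use only the bound on $|W_i|$ in \eqref{eq:Wi}. We get
\[
\Bigl(\sum_{m=2}^nb_m(B,W_i)^q\Bigr)^{1/q}\lesssim(1+U_n)(\rho_i/\rho)^{\beta-a}.
\]
As for $u$, (H1) and (H3) give $o_ru\lesssim\omega_{2r}u+(r/\delta\rho)^\beta$. Since $q\ge2$, \eqref{eq:gamma} gives $\sum_r(r^{-a}\omega_{2r}u)^q\lesssim\Gamma_s(u)^p$. By \eqref{eq:hyp}, the sum $\sum_mb_m(B,u)^q$ is therefore bounded in terms of $\delta$ alone.

Adding the pieces and taking the supremum, we find
\[
U_n\le C'_\delta+C\delta^{\beta-a}U_n,
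\]
with $C$ independent of $\delta$ and $n$. Taking $\delta$ small shows that $\sup_nU_n<\infty$.

\emph{Step 2: the exponent improves.}
Let $N_k$ be the supremum of $b_k$ over admissible pairs. Fix an admissible pair $(B,f)$ and $m\ge2$. Cover $B$ with bounded overlap by balls $B'$ of radius $\rho'=2^{-m}\rho$ centered in $B$. If $c$ is the value of $f$ at the center of $B'$, then
\[
[f-c]_{2B'}\le o_{4\rho'}f(x)+2^{-m\beta}\qquad\text{for every }x\in B'\cap B.
\]
Also $\mu(B')\lesssim\mu(B'\cap B)$, because $X$ is geodesic and doubling. Apply the definition of $N_k$ to $f-c$ on each $B'$ and sum. This yields
\begin{equation}\label{eq:datko}
b_{m+k}(B,f)\le CN_k\bigl(b_{m-2}(B,f)+2^{-m(\beta-a)}\bigr).
\end{equation}
By Step 1 the $N_k$ are bounded. Take $k=n-m$, raise \eqref{eq:datko} to the power $q$, and average over $2\le m\le n$. Using Step 1 once more, we get $N_n^q\lesssim1/n$.

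We can therefore fix $k$ with $CN_k\le1/2$ in \eqref{eq:datko}. Then $N_{m+k}\le\frac12(N_{m-2}+2^{-m(\beta-a)})$ for all $m\ge2$, and so $N_n\lesssim2^{-\varepsilon n}$ for some $\varepsilon>0$. Thus \eqref{eq:alpha} holds with an exponent larger than $s/2$.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{thm:main}
Let $1<p<\infty$ and $0<s<\beta$. The following are equivalent.
\begin{enumerate}
\item $s<\sigma(p)$.
\item For all $f,g\in L^p_s\cap L^\infty$, the product $fg$ lies in $L^p_s$ and \eqref{eq:leibniz} holds.
\end{enumerate}
If $X$ is compact and locally self-similar, they are also equivalent to each of the following.
\begin{enumerate}
\item[(3)] $L^p_s\cap L^\infty$ is an algebra.
\item[(4)] The square of every smooth function lies in $L^p_s$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). By the Cauchy-Schwarz inequality and Lemma \ref{lem:suff},
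\[
\|\Gamma_s(f,g)\|_p^2\lesssim\|f\|_\infty\|A^\theta g\|_p\cdot\|g\|_\infty\|A^\theta f\|_p .
\]
So (2) follows from \eqref{eq:defect}.

Assume (2), and let $u=P_{(\delta\rho)^\beta}F$ with $|F|\le1_{2B}$. By \eqref{eq:defect} and the analyticity of $P_t$ on $L^p$,
\[
\|\Gamma_s(u)\|_p\lesssim\|u\|_\infty\|A^\theta u\|_p\lesssim(\delta\rho)^{-s}\mu(B)^{1/p}.
\]
This is \eqref{eq:hyp}, so (1) holds.

Clearly (2) implies (3), and (3) implies (4). Assume (4). By Lemma \ref{lem:defect}, $f\mapsto\|\Gamma_s(f)\|_p^{1/2}$ is a finite seminorm on the Fr\'echet space of smooth functions. It is lower semicontinuous by Fatou's lemma, hence continuous by Baire's theorem. As it vanishes on constants, it is $\lesssim\|A^nf\|_2$ for some $n\ge1$. For $u$ as above we have $\|A^nu\|_2\lesssim(\delta\rho)^{-n\beta}$. This gives \eqref{eq:hyp} for $\rho\ge\rho_0$, and Lemma \ref{lem:nec} yields (1).
\end{proof}

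\begin{rem}
For $s<\sigma(p)$ the same proof gives the Kato-Ponce form of \eqref{eq:leibniz}, in which the pair of exponents $(\infty,p)$ on the right is replaced by any pair $(p_1,p_2)$ allowed in Lemma \ref{lem:suff}.
\end{rem}

\begin{example}
Gaussian estimates do not give any positive lower bound for $\sigma(p)$ that is uniform in the space and in $p$. On $\mathbb R^2$ consider Meyers' operator \cite{Mey}, whose coefficient matrix has eigenvalue $1$ in the radial direction and $\varepsilon^2$ in the angular direction, where $0<\varepsilon<1$. In polar coordinates, $|x|^\varepsilon\cos\vartheta$ is a solution. Let $f$ be its product with a Euclidean smooth cut-off that equals $1$ near the origin. Then $f\in L^p_2\cap L^\infty$, while $\Gamma_s(f)(x)\gtrsim|x|^{2\varepsilon-s}$ near the origin by \eqref{eq:gamma}. Hence $\sigma(p)\le2\varepsilon+2/p$.
\end{example}

\section{The critical order on fractals}\label{sec:fractals}

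In this section $\beta>2$. We first show that the Leibniz rule breaks down strictly below the order of the Laplacian, and that every non-constant regular function witnesses this.

\begin{thm}\label{thm:gap}
For each $1<p<\infty$ there is $\delta\in(0,\beta)$ with the following property. If $f$ is non-constant and $f,Af\in L^p\cap L^\infty$, then $f^2\notin L^p_{\beta-\delta}$. Consequently $\sigma(p)<\beta$, and the equivalences in Theorem \ref{thm:main} hold for all $s>0$.
\end{thm}

\begin{proof}
For small $\varepsilon>0$ there are nested Borel partitions of $X$ into cubes such that each cube $Q$ of generation $n$ satisfies $B(x_Q,\varepsilon^n/3)\subset Q\subset B(x_Q,2\varepsilon^n)$; see \cite{HK}. Write $D_Q=\nu_f(Q)/\mu(Q)$ and normalize so that $\|Af\|_\infty\le1$.

We claim that $\varepsilon$ and $C_1$ can be chosen, depending only on $X$, so that every cube $Q$ of generation $n$ with $D_Q\ge C_1\varepsilon^{n\beta}$ has a child $Q'$ with $D_{Q'}\notin[D_Q/2,2D_Q]$.

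Suppose that $Q$ has no such child, and put $r=\varepsilon^n$ and $B=B(x_Q,r/3)$. For $\varepsilon$ small, $\nu_f(B(y,3\Lambda\varepsilon r))\lesssim D_QV(y,\varepsilon r)$ for all $y\in\frac12B$. By the Poincar\'e inequality, the mean square oscillation of $f$ on $B(y,3\varepsilon r)$ is $\lesssim(\varepsilon r)^\beta D_Q$. Each such $y$ is joined to $x_Q$ by a chain of $\lesssim1/\varepsilon$ of these balls, placed along a geodesic. So for a suitable constant $c$,
\[
\|f-c\|^2_{2,\frac12B}\lesssim\varepsilon^{\beta-2}r^\beta D_Q .
\]
The Caccioppoli inequality now gives $\nu_f(\frac14B)\lesssim(\varepsilon^{\beta-2}+C_1^{-1})D_Q\,\mu(B)$. On the other hand, the children of $Q$ contained in $\frac14B$ cover $\frac18B$, so $\nu_f(\frac14B)\gtrsim D_Q\,\mu(B)$. The implied constants do not depend on $\varepsilon$ or $C_1$. Since $\beta>2$, this is a contradiction when $\varepsilon$ is small and $C_1$ is large, and the claim is proved.

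Fix a cube $Q_0$ with $\nu_f(Q_0)>0$. Let $m_n=\sum\mu(Q)D_Q^p$, summed over the subcubes of $Q_0$ of generation $n$. The function $\phi(x)=x^p-1-p(x-1)$ is non-negative on $[0,\infty)$ and bounded away from zero outside $[1/2,2]$. Summing over the children of $Q$ gives
\[
\sum_{Q'}\mu(Q')D_{Q'}^p-\mu(Q)D_Q^p=D_Q^p\sum_{Q'}\mu(Q')\,\phi(D_{Q'}/D_Q).
\]
Each child has at least a fixed fraction of the measure of its parent. Therefore $m_n$ is non-decreasing, and by the claim
\[
m_{n+1}\ge m_n+2\eta\,(m_n-C\varepsilon^{n\beta p})
\]
for some $\eta>0$ depending only on $X$ and $p$. It follows that $m_n\ge c(1+\eta)^n$, where from now on $c>0$ may depend on $f$.

For $x$ in a cube $Q$ of generation $n$, the Caccioppoli inequality gives $D_Q\lesssim\varepsilon^{-n\beta}(\omega_{8\varepsilon^n}f(x))^2+\varepsilon^{n\beta}$. Choose $\delta\in(0,\beta)$ with $\varepsilon^{-\delta p}\le1+\eta$. Then
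\[
\|\omega_{8\varepsilon^n}f\|_{2p}^2\ge c\,\varepsilon^{n(\beta-\delta)}\qquad\text{for large }n.
\]
By \eqref{eq:gamma},
\begin{equation}\label{eq:lower}
\|\Gamma_s(f)\|_p^p\gtrsim\sum_k\bigl(2^{-ks}\|\omega_{2^k}f\|_{2p}^2\bigr)^p,
\end{equation}
and this sum diverges for $s=\beta-\delta$. By Lemma \ref{lem:defect}, $f^2\notin L^p_{\beta-\delta}$.

Finally, take a non-constant $f=P_1F$ with $F$ bounded and compactly supported. It lies in every $L^p_s$, so statements (2)--(4) of Theorem \ref{thm:main} fail for all $s\ge\beta-\delta$. Hence $\sigma(p)\le\beta-\delta$.
\end{proof}

We turn to explicit values. Let $X$ be a nested fractal with maps $F_1,\dots,F_N$ and its standard Neumann Laplacian \cite{Kig}. Cells of level $n$ have geodesic diameter $\sim\ell^{-n}$, and the Laplacian scales by $\tau=\ell^\beta$. Let $\mathcal H$ be the space of harmonic functions modulo constants, with the energy norm. For a word $w$ put $T_wv=v\circ F_w$, and define
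\[
\|v\|_{q,n}=\Bigl(N^{-n}\sum_{|w|=n}\|T_wv\|^q\Bigr)^{1/q}.
\]
Self-similarity of the energy says that $\|v\|_{2,n}=\tau^{-n/2}\|v\|$.

\begin{prop}\label{prop:nested}
Let $q=2p$, and suppose that $\|v\|_{q,n}\sim\varrho^n\|v\|$ for $v\in\mathcal H$ and $n\ge0$. Then $\ell^{-\alpha(q)}=\varrho$. Moreover, $f^2\notin L^p_{\sigma(p)}$ for every non-constant $f\in\dom A$ with $Af$ bounded.
\end{prop}

\begin{proof}
Suppose that $|Af|\le1$ on a cell $F_w(X)$ of level $m$. For a word $w'$ extending $w$, let $v_{w'}\in\mathcal H$ have the same boundary values as $f\circ F_{w'}$. Since the Green operator is bounded,
\begin{gather*}
\|v_{w'i}-T_iv_{w'}\|\lesssim\tau^{-|w'|},\\
\|v_{w'}\|\lesssim\osc_{F_{w'}(X)}f\lesssim\|v_{w'}\|+\tau^{-|w'|}.
\end{gather*}
We have $\varrho\ge\tau^{-1/2}$ because $q\ge2$. Telescoping therefore gives
\begin{equation}\label{eq:telescope}
\Bigl(N^{-n}\sum_{|z|=n}\|v_{wz}-T_zv_w\|^q\Bigr)^{1/q}\lesssim\sum_{j<n}\tau^{-m-j}\varrho^{n-j}\lesssim\tau^{-m}\varrho^n .
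\end{equation}
A ball is connected and is covered by boundedly many cells of comparable size. So \eqref{eq:alpha} holds with $\ell^{-a}=\varrho$.

Now let $f\in\dom A$ be non-constant with $|Af|\le1$. Since $\E(f,f)>0$, we have $\max_{|w|=m}\|v_w\|\ge c\tau^{-m/2}$ for large $m$. Hence there is a word $w$ for which $\|v_w\|\tau^{|w|}$ is as large as we please. For such a $w$, the term $\|v_w\|_{q,n}$ dominates the error in \eqref{eq:telescope}, for all $n$. Together with (H3) this gives $\|\omega_{C\ell^{-n}}f\|_q\ge c\varrho^n$ for large $n$. Thus $\ell^{-\alpha(q)}=\varrho$, and the sum in \eqref{eq:lower} diverges at $s=\sigma(p)$.
\end{proof}

\begin{example}\label{ex:sg}
On the Sierpinski gasket $N=3$, $\ell=2$ and $\tau=5$. The seminorm $\|\cdot\|_{q,n}$ is invariant under the symmetries of the triangle, which act irreducibly on $\mathcal H$. So its maximum and minimum on the unit circle are comparable, uniformly in $n$. The maximum is submultiplicative in $n$ and the minimum is supermultiplicative. Hence the hypothesis of Proposition \ref{prop:nested} holds for every $q$.

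Each $T_i$ is symmetric with eigenvalues $3/5$ and $1/5$, and the three principal axes differ by rotations through $2\pi/3$. If the unit vector $v$ makes the angle $\vartheta_i$ with the $i$th axis, then $\|T_iv\|^2=(5+4\cos2\vartheta_i)/25$. It follows that $\frac13\sum_i\|T_iv\|^4=33/625$ for every unit vector $v$. (Sums of this type were used in \cite{AHS} to compute dimensions of energy measures.) So $\varrho^4=33/625$ for $q=4$, and
\[
\frac{\sigma(2)}\beta=\frac{\log(625/33)}{\log25}.
\]
\end{example}

\begin{example}\label{ex:vicsek}
On the Vicsek set $N=5$ and $\ell=3$. A harmonic function is linear on the four half-diagonals and constant on each branch attached to them. Hence $\|v\|_{q,n}\sim3^{-n}(3/5)^{n/q}\|v\|$, and
\[
\sigma(p)=2+\frac{\log(5/3)}{p\log3}\qquad\text{for all }1<p<\infty.
\]
\end{example}

\section{Pseudo-differential operators with variable coefficients}\label{sec:psdo}

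In this section $X$ is compact and $\beta\ge2$. Distributions are the continuous linear functionals on the space of smooth functions, and $L^p_s=(I+A)^{-s/\beta}L^p$ for all real $s$. We fix $1<p<\infty$ and put
\[
I_p=(-\sigma(p'),\sigma(p)).
\]
Let $\{\phi_k\}$ be a real orthonormal basis of eigenfunctions of $A$, with eigenvalues $\lambda_k$. The next definition is that of \cite[Section 9]{IRS}, except that orders are measured so that $A$ has order $\beta$, and that we keep the zero eigenvalue.

\begin{defn}
The class $S^m$ consists of the functions $a(x,\lambda)$ on $X\times[0,\infty)$ that are smooth in both variables and satisfy
\[
|\partial_\lambda^k\Delta_x^ja(x,\lambda)|\le C_{j,k}(1+\lambda)^{m/\beta-k}\qquad\text{for all }j,k\ge0.
\]
For smooth $u$ we set $a(x,A)u=\sum_ka(x,\lambda_k)\langle u,\phi_k\rangle\phi_k$. The same formula defines $(ab)(x,A)$, although a product of symbols need not be smooth in $x$.
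\end{defn}

As in \cite{IRS}, a symbol $a\in S^m$ can be expanded as
\begin{equation}\label{eq:expand}
a(x,\lambda)=\sum_k\phi_k(x)a_k(\lambda),
\end{equation}
where every $S^m$ seminorm of $a_k$ decays faster than any power of $\lambda_k$. The norms $\|\phi_k\|_\infty+\|A\phi_k\|_\infty$ and the eigenvalue counting function grow at most polynomially. So all the sums over $k$ below converge in operator norm.

We use two facts about constant coefficients, both from \cite{DOS}. First, if $b\in S^m$ does not depend on $x$, then $b(A)$ maps $L^p_{s+m}$ to $L^p_s$ for every $s$. Second, if $\chi$ ranges over a bounded subset of $C_c^\infty(0,\infty)$, then for every $n$ the kernel of $\chi(2^{-j\beta}A)$ is
\begin{equation}\label{eq:kernel}
\lesssim V(x,2^{-j})^{-1}(1+2^jd(x,y))^{-n}.
\end{equation}
We call such an operator a \emph{block of frequency $j$}. For $j\le2$ we also allow $\chi$ to be non-zero near the origin; these blocks have finite rank and satisfy \eqref{eq:kernel} trivially. Fix a smooth partition of unity $\sum_{j\ge0}\psi_j=1$ on $[0,\infty)$ such that $\Psi_j=\psi_j(A)$ is a block of frequency $j$ and $\psi_i\psi_j=0$ for $|i-j|\ge2$.

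\begin{lem}\label{lem:comm}
Let $\phi$ be real and smooth, let $b\in S^m$ be independent of $x$, and let $0\le\gamma<\kappa$. Suppose that
\begin{equation}\label{eq:range}
s,\ s+m,\ s-\gamma,\ s+m-\gamma\ \in\ I_p .
\end{equation}
Then $[b(A),\phi]$ maps $L^p_{s+m-\gamma}$ to $L^p_s$. Its norm is at most $\|\phi\|_\infty+\|A\phi\|_\infty$ times a seminorm of $b$.
\end{lem}

\begin{proof}
Assume $\|\phi\|_\infty+\|A\phi\|_\infty\le1$. Choose $\kappa_1\in(\gamma,\kappa)$, $\sigma_1\in(0,\sigma(p))$ and $\sigma_2\in(0,\sigma(p'))$ so that the four numbers in \eqref{eq:range} lie in $(-\sigma_2,\sigma_1)$. By Definition \ref{def:alpha}, $\phi$ is H\"older continuous with exponent $\kappa_1$.

We first show that if $\Phi$ and $\Psi$ are blocks of frequencies $i$ and $j$ with $i\ge j+3$, then
\begin{equation}\label{eq:block}
\|[\Phi,\phi]\Psi\|_{p\to p}\lesssim2^{-(i-j)\sigma_1}2^{-j\kappa_1}.
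\end{equation}
Let $u=\Psi v$ and $R=2^{-j}$. Since $\Phi1=0$,
\[
[\Phi,\phi]u(x)=u(x)\,\Phi\phi(x)+\int\Phi(x,y)(\phi(y)-\phi(x))(u(y)-u(x))\,d\mu(y).
\]
The first term satisfies \eqref{eq:block} because $|\Phi\phi|\lesssim2^{-i\beta}$. By \eqref{eq:kernel}, for any $L$ the second term is
\begin{equation}\label{eq:second}
\lesssim\sum_{n\ge0}2^{-nL}\,o_{r_n}\phi(x)\,o_{r_n}u(x),\qquad r_n=2^{n-i}.
\end{equation}
On a ball $B$ of radius $R$ we have $[u]_{2B}\lesssim\inf_B\M v$, and $[\phi-c]_{2B}\lesssim R^{\kappa_1}$ for a suitable constant $c$. If $r\le R$, apply \eqref{eq:alpha} with $q=2p$ and $a=\sigma_1/2$ to both factors, and sum over a cover by such balls. This gives
\[
\|o_r\phi\cdot o_ru\|_p\lesssim(r/R)^{\sigma_1}R^{\kappa_1}\|v\|_p .
\]
If $r=r_n>R$, use instead $o_r\phi\lesssim r^{\kappa_1}$ and $o_ru\lesssim(r/R)^C\M v$. As $r_n/R\le2^n$, this gives the same bound with an extra factor $2^{C'n}$. Taking $L$ large in \eqref{eq:second} proves \eqref{eq:block}.

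Let $T=[b(A),\phi]$. For $i\ge j+3$,
\[
\Psi_iT\Psi_j=[(b\psi_i)(A),\phi]\,\Psi_j-[\Psi_i,\phi]\,(b\psi_j)(A),
\]
and \eqref{eq:block} applies to both terms. For $j\ge i+3$ we take adjoints and use \eqref{eq:block} on $L^{p'}$. For $|i-j|\le2$ we may replace $b(A)$ by $2^{jm}$ times a block of frequency $j$. The commutator of that block with $\phi$ has norm $\lesssim2^{-j\kappa_1}$, by \eqref{eq:kernel} and the H\"older continuity of $\phi$. In all cases,
\[
\|\Psi_iT\Psi_j\|_{p\to p}\lesssim(2^{im}+2^{jm})\,2^{-\kappa_1\min(i,j)}\times
\begin{cases}2^{-(i-j)\sigma_1},&i\ge j,\\ 2^{-(j-i)\sigma_2},&i<j.\end{cases}
\]
The norm of $T$ from $L^p_{s+m-\gamma}$ to $L^p_s$ is at most a multiple of
\[
\sum_{i,j}2^{is}\,2^{-j(s+m-\gamma)}\|\Psi_iT\Psi_j\|_{p\to p}.
\]
The terms with $i=j+n$, $n\ge0$, are $\lesssim2^{-j(\kappa_1-\gamma)}2^{n(s-\sigma_1)}(1+2^{nm})$. Those with $j=i+n$ are $\lesssim2^{-i(\kappa_1-\gamma)}2^{-n(s-\gamma+\sigma_2)}(1+2^{-nm})$. Both families are summable by our choice of exponents.
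\end{proof}

\begin{thm}[Symbolic calculus]\label{thm:calculus}
Let $a\in S^m$ and $b\in S^{m'}$.
\begin{enumerate}
\item If $s\in I_p$, then $a(x,A)$ is bounded from $L^p_{s+m}$ to $L^p_s$.
\item If $0\le\gamma<\kappa$ and \eqref{eq:range} holds, then the following operators are bounded:
\begin{align*}
a(x,A)\,b(x,A)-(ab)(x,A)&:L^p_{s+m+m'-\gamma}\to L^p_s,\\
a(x,A)^*-\bar a(x,A)&:L^p_{s+m-\gamma}\to L^p_s .
\end{align*}
\item If $\beta>2$ and $X$ is locally self-similar, then for every $s\notin I_p$ some operator of order zero is unbounded on $L^p_s$. On the Sierpinski gasket and the Vicsek set, multiplication by any non-constant real smooth function is such an operator.
\end{enumerate}
\end{thm}

\begin{proof}
Write $J=(I+A)^{1/\beta}$. For $s\in I_p$, Lemma \ref{lem:comm} with $\gamma=0$ shows that $[J^s,\phi_k]$ maps $L^p_s$ to $L^p$. Since $J^s(\phi_ku)=\phi_kJ^su+[J^s,\phi_k]u$, multiplication by $\phi_k$ is bounded on $L^p_s$, with norm growing at most polynomially in $\lambda_k$. Now (1) follows from \eqref{eq:expand}.

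The two operators in (2) are
\[
\sum_{k,l}\phi_k\,[a_k(A),\phi_l]\,b_l(A)\qquad\text{and}\qquad\sum_k[\bar a_k(A),\phi_k].
\]
So (2) follows from Lemma \ref{lem:comm} and the bound just proved.

For (3), let $s\ge\sigma(p)$. By Theorems \ref{thm:main} and \ref{thm:gap} there is a smooth $f$ with $f^2\notin L^p_s$, so multiplication by $f$ does not preserve $L^p_s$. By Proposition \ref{prop:nested}, every non-constant smooth $f$ has this property in Examples \ref{ex:sg} and \ref{ex:vicsek}. The case $s\le-\sigma(p')$ follows by duality.
\end{proof}

We say that $a\in S^m$ is \emph{elliptic} if $|a(x,\lambda)|\ge c\lambda^{m/\beta}$ for all $x$ and all large $\lambda$.

\begin{cor}
Let $a\in S^m$ be elliptic and let $s,s_0\in I_p$. Then $a(x,A):L^p_{s+m}\to L^p_s$ is Fredholm. If $u\in L^p_{s_0+m}$ and $a(x,A)u\in L^p_s$, then $u\in L^p_{s+m}$.
\end{cor}

\begin{proof}
After composing on the right with $J^{-m}$ we may take $m=0$. Let $T=a(x,A)$, and write $\equiv$ for equality modulo compact operators on $L^p$. The inclusion $L^p\subset L^p_{-\gamma}$ is compact for $\gamma>0$. So Lemma \ref{lem:comm} with a small $\gamma$ gives $J^sTJ^{-s}\equiv T$. It also shows that constant coefficient operators of order zero commute modulo compact operators with smooth functions, and hence, by density, with continuous functions.

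Let $\{\chi_i\}$ be a finite continuous partition of unity with $\chi_i$ supported in $B(x_i,\varepsilon)$. Choose symbols $b_i(\lambda)$, bounded in $S^0$ uniformly in $i$ and $\varepsilon$, that equal $1/a(x_i,\lambda)$ for large $\lambda$. Put $S=\sum_i\chi_i^{1/p'}b_i(A)\chi_i^{1/p}$. Then
\[
ST\equiv TS\equiv I+\sum_i\chi_i^{1/p'}E_i\,\chi_i^{1/p},\qquad E_i=1_{B(x_i,\varepsilon)}\bigl(T-a(x_i,A)\bigr)b_i(A).
\]
By H\"older's inequality the last sum has norm at most $\max_i\|E_i\|$, and by \eqref{eq:expand} this tends to zero with $\varepsilon$. So $T$ is Fredholm on $L^p$. It is therefore Fredholm on every $L^p_s$ with $s\in I_p$, with the same index.

Let $s>s_0$. On passing from $s_0$ to $s$, the kernel of $T$ can only shrink and the annihilator of its range can only grow. The index is unchanged, so neither of them changes. The regularity statement follows.
\end{proof}

Finally we prove the conjecture made in \cite[Section 9]{IRS}. On nested fractals the resistance metric used there is comparable to a power of $d$ \cite{Bar}, so the choice of metric does not matter.

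\begin{thm}
Let $a\in S^0$ and $0<\gamma<\kappa$. Off the diagonal, $a(x,A)$ has a kernel $K$ with $|K(x,y)|\lesssim V(x,d(x,y))^{-1}$ and
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\Bigl(\frac{d(x,x')}{d(x,y)}\Bigr)^{\gamma}\frac1{V(x,d(x,y))}
\]
whenever $d(x,x')\le d(x,y)/2$. Thus $a(x,A)$ is a Calder\'on-Zygmund operator in the sense of \cite[Section I.6.5]{Ste93}. In particular it is of weak type $(1,1)$.
\end{thm}

\begin{proof}
First let $a$ be independent of $x$, and let $K_j$ be the symmetric kernel of $(a\psi_j)(A)$. Both $K_j$ and $2^{-j\beta}A_xK_j$ satisfy \eqref{eq:kernel}. By \eqref{eq:alpha} with $q=\infty$, the difference $|K_j(x,y)-K_j(x',y)|$ is at most $(2^jd(x,x'))^\gamma$ times a bound of the form \eqref{eq:kernel}. For $d(x,x')>2^{-j}$ this already follows from \eqref{eq:kernel}. Summing over $j$ with the doubling and reverse doubling properties of $\mu$ gives both estimates.

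In general $K(x,y)=\sum_k\phi_k(x)K^{(k)}(x,y)$, where $K^{(k)}$ is the kernel of $a_k(A)$. The kernels $K^{(k)}$ satisfy the two estimates with rapidly decreasing constants. Since $X$ is bounded,
\[
|\phi_k(x)-\phi_k(x')|\lesssim(1+\lambda_k)^C\bigl(d(x,x')/d(x,y)\bigr)^\gamma ,
\]
so $K$ satisfies them too. Boundedness on $L^2$ is part of Theorem \ref{thm:calculus}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCRST} P. Alonso Ruiz, F. Baudoin, L. Chen, L. Rogers, N. Shanmugalingam and A. Teplyaev, \emph{Besov class via heat semigroup on Dirichlet spaces III: BV functions and sub-Gaussian heat kernel estimates}, Calc. Var. Partial Differential Equations \textbf{60} (2021).

\bibitem{AB} S. Andres and M. T. Barlow, \emph{Energy inequalities for cutoff functions and some applications}, J. Reine Angew. Math. \textbf{699} (2015).

\bibitem{AHS} J. Azzam, M. A. Hall and R. S. Strichartz, \emph{Conformal energy, conformal Laplacian, and energy measures on the Sierpinski gasket}, Trans. Amer. Math. Soc. \textbf{360} (2008).

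\bibitem{BBR} N. Badr, F. Bernicot and E. Russ, \emph{Algebra properties for Sobolev spaces: applications to semilinear PDEs on manifolds}, J. Anal. Math. \textbf{118} (2012).

\bibitem{Bar} M. T. Barlow, \emph{Diffusions on fractals}, Lecture Notes in Math., vol. 1690, Springer, 1998.

\bibitem{BB} M. T. Barlow and R. F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. \textbf{51} (1999).

\bibitem{BBK} M. T. Barlow, R. F. Bass and T. Kumagai, \emph{Stability of parabolic Harnack inequalities on metric measure spaces}, J. Math. Soc. Japan \textbf{58} (2006).

\bibitem{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem{BST} O. Ben-Bassat, R. S. Strichartz and A. Teplyaev, \emph{What is not in the domain of the Laplacian on Sierpinski gasket type fractals}, J. Funct. Anal. \textbf{166} (1999).

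\bibitem{BBW} H. Berens, P. L. Butzer and U. Westphal, \emph{Representation of fractional powers of infinitesimal generators of semigroups}, Bull. Amer. Math. Soc. \textbf{74} (1968).

\bibitem{BCF} F. Bernicot, T. Coulhon and D. Frey, \emph{Sobolev algebras through heat kernel estimates}, J. \'Ec. polytech. Math. \textbf{3} (2016).

\bibitem{BF14} F. Bernicot and D. Frey, \emph{Pseudodifferential operators associated with a semigroup of operators}, J. Fourier Anal. Appl. \textbf{20} (2014).

\bibitem{BF18} F. Bernicot and D. Frey, \emph{Sobolev algebras through a `carr\'e du champ' identity}, Proc. Edinb. Math. Soc. \textbf{61} (2018).

\bibitem{CQ} S. Cao and H. Qiu, \emph{Equivalence of Besov spaces on p.c.f. self-similar sets}, Canad. J. Math. \textbf{76} (2024).

\bibitem{CR} T. Coulhon and L. G. Rogers, \emph{Sobolev algebra counterexamples}, 2018.

\bibitem{CRT} T. Coulhon, E. Russ and V. Tardivel-Nachef, \emph{Sobolev algebras on Lie groups and Riemannian manifolds}, Amer. J. Math. \textbf{123} (2001).

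\bibitem{Dav} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. \textbf{55} (1997).

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. \textbf{196} (2002).

\bibitem{FHK} P. J. Fitzsimmons, B. M. Hambly and T. Kumagai, \emph{Transition density estimates for Brownian motion on affine nested fractals}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem{GHL} A. Grigor'yan, J. Hu and K.-S. Lau, \emph{Generalized capacity, Harnack inequality and heat kernels of Dirichlet forms on metric measure spaces}, J. Math. Soc. Japan \textbf{67} (2015).

\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. \textbf{36} (1972).

\bibitem{HK} T. Hyt\"onen and A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. \textbf{126} (2012).

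\bibitem{IRS} M. Ionescu, L. G. Rogers and R. S. Strichartz, \emph{Pseudo-differential operators on fractals and other metric measure spaces}, Rev. Mat. Iberoam. \textbf{29} (2013).

\bibitem{KM} N. Kajino and M. Murugan, \emph{On singularity of energy measures for symmetric diffusions with full off-diagonal heat kernel estimates}, Ann. Probab. \textbf{48} (2020).

\bibitem{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier-Stokes equations}, Comm. Pure Appl. Math. \textbf{41} (1988).

\bibitem{Kig} J. Kigami, \emph{Analysis on fractals}, Cambridge University Press, 2001.

\bibitem{Mey} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963).

\bibitem{Paz} A. Pazy, \emph{Semigroups of linear operators and applications to partial differential equations}, Springer, 1983.

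\bibitem{Ste61} E. M. Stein, \emph{The characterization of functions arising as potentials}, Bull. Amer. Math. Soc. \textbf{67} (1961).

\bibitem{Ste93} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{Str67} R. S. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. \textbf{16} (1967).

\bibitem{Str03} R. S. Strichartz, \emph{Function spaces on fractals}, J. Funct. Anal. \textbf{198} (2003).

\end{thebibliography}

\end{document}
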